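\documentclass[11pt]{article}
\usepackage{amsmath, amsfonts, amsthm, amssymb}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\hd}{\dim_{\mathrm{H}}}
\newcommand{\ubd}{\overline{\dim}_{\mathrm{B}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}

\title{Projections of $(\times m,\times n)$-invariant sets and measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study projections of sets and measures which are invariant under the toral endomorphism $(x,y)\mapsto(mx,ny)$. When $\log m/\log n$ is irrational, we prove that every non-principal projection of every closed invariant set, and of every invariant measure, has the Hausdorff dimension predicted by Marstrand's theorem. This answers a question of Ferguson, Jordan and Shmerkin and confirms a conjecture stated by Ferguson, Fraser and Sahlsten. The result was known for products, for sofic sets and for Gibbs measures. When $\log m/\log n$ is rational, we obtain the same conclusion for all irrational slopes. We also treat higher dimensional tori and non-linear maps. The proof approximates an arbitrary ergodic measure from outside by a self-affine carpet with uniform fibres.

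\medskip
\noindent\emph{Mathematics Subject Classification} 2020: primary: 28A80, 37C45.

\medskip
\noindent\emph{Key words and phrases}: toral endomorphism, invariant measure, projection, self-affine carpet, Hausdorff dimension.
\end{abstract}

\section{Introduction}

Marstrand's theorem \cite{marstrand} gives the Hausdorff dimension of almost every orthogonal projection of a planar Borel set, but it does not identify a single direction for which its conclusion holds. Following Furstenberg, one expects that a set with dynamical symmetries has no exceptional directions beyond those forced by its algebraic structure. The best known result of this kind is due to Hochman and Shmerkin \cite{hs}, and concerns the product of a $\times m$-invariant set with a $\times n$-invariant set. Such a product is invariant under $(x,y)\mapsto(mx,ny)$, but it is a very special invariant set, since the digits of its two coordinates do not interact. In this paper we allow them to interact in an arbitrary way, and show that no new exceptional directions appear.

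\subsection{Invariant sets and measures: structure and dimension}

Fix $d\geq2$ and integers $2\leq m_1<\dots<m_d$. Identify the $d$-torus with $[0,1)^d\subset\R^d$ and let
\[
T(z_1,\dots,z_d)=(m_1z_1,\dots,m_dz_d) \pmod 1 .
\]
When $d=2$ we also write $m,n$ for $m_1,m_2$. An \emph{invariant set} is a non-empty set $X$, closed in the torus, with $T(X)\subseteq X$. An \emph{invariant measure} is a Borel probability measure $\mu$ with $T\mu=\mu$. The dimension of a measure is
\[
\dim\mu=\inf\{\hd A: A \text{ is a Borel set with } \mu(A)>0\},
\]
and $\mu$ is \emph{exact dimensional} if $\log\mu(B(z,\delta))/\log\delta\to\dim\mu$ as $\delta\to0$ for $\mu$-almost all $z$. Throughout, $B(z,\delta)$ is a closed ball, $N_\delta(E)$ is the least number of sets of diameter at most $\delta$ which cover $E$, and $\ubd$ is upper box dimension.

Let $\mathcal{A}=\prod_{i=1}^d\{0,\dots,m_i-1\}$. A sequence $\omega=(\omega_j)_{j\geq1}$ of letters $\omega_j=(\omega_j^1,\dots,\omega_j^d)\in\mathcal{A}$ codes the point $\Pi\omega$ with coordinates $\sum_j\omega_j^i m_i^{-j}$. Taking digit expansions lifts an ergodic invariant measure $\mu$ to an ergodic shift invariant measure $\mathbb{P}$ with $\Pi\mathbb{P}=\mu$. Let $h_i$ be the entropy of the process $(\omega^1_j,\dots,\omega^i_j)_{j\geq1}$ under $\mathbb{P}$, and put $h_0=0$. The dimension theory of these objects is due to Kenyon and Peres \cite{kp}; for exact dimensionality see also \cite{fenghu}.

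\begin{thm}[Kenyon--Peres]\label{kpthm}
Every ergodic invariant measure $\mu$ is exact dimensional, with
\begin{equation}\label{ly}
\dim\mu=\sum_{i=1}^d\frac{h_i-h_{i-1}}{\log m_i}.
\end{equation}
Every invariant set $X$ with $T(X)=X$ carries an ergodic invariant measure of dimension $\hd X$.
\end{thm}

Much less is known about projections. Suppose that $d=2$, that $\log m/\log n\notin\Q$, and that $\pi$ is a projection onto a line other than the two axes. The expected relationships are
\begin{equation}\label{expected}
\hd\pi(X)=\min\{1,\hd X\}\qquad\text{and}\qquad\dim\pi\mu=\min\{1,\dim\mu\}.
\end{equation}
Peres and Shmerkin \cite{ps} proved the first of these for products of self-similar sets, and Hochman and Shmerkin \cite{hs} proved both for all invariant products. Products with more factors are considered in \cite{shmerkin,corso}. Ferguson, Jordan and Shmerkin \cite{fjs} obtained (\ref{expected}) for Bedford--McMullen carpets and sofic sets, and asked whether it holds for every invariant set. The version for all invariant measures appears as a conjecture in the work of Ferguson, Fraser and Sahlsten \cite{ffs}, who verified it for Bernoulli measures. Almarza \cite{almarza} extended this to Gibbs measures on transitive subshifts of finite type.

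Recent progress has concerned other self-affine measures: diagonal ones with overlaps \cite{pyorala} and strongly irreducible ones \cite{bkk}. In the conformal case $m=n$, arbitrary ergodic measures are covered by work of Jordan and Rapaport \cite{jr}. See \cite{seventy,survey} for surveys. To our knowledge, both statements in (\ref{expected}) have remained open in general.

\subsection{Uniform sponges}\label{sponges}

Our starting point is an argument of Fraser \cite[Section 4.4]{inhom}, which gives a lower bound for the upper box dimension of an inhomogeneous self-affine carpet. It has two steps. For a system with a single linear part, each cylinder is replaced, at the scale of its short side, by its shadow on the long side, and the problem becomes one of counting. A general system is then reduced to this case by passing to a high iterate and keeping only words of typical composition, a device which goes back to \cite[Lemma 4.3]{fjs}.

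This reduction approximates from within, and a general invariant set need not contain any carpet at all. We therefore run it in the opposite direction, and use the typical words to build a homogeneous system which is slightly \emph{too large}. The atypical words are collected in an auxiliary compact set $C$. As with a condensation set, we know nothing about the geometry of $C$, but here we can arrange for its box dimension to be small.

The homogeneous systems are defined as follows. Write $[R]=\{1,\dots,R\}$. Let $M_i=m_i^N$ for some $N\geq1$, let $R_1,\dots,R_d\geq2$ be integers, and let
\[
e_i:[R_1]\times\dots\times[R_i]\to\Z\cap[0,M_i/2)\qquad(1\leq i\leq d)
\]
be functions which are injective in their last variable. An \emph{array} is a family $r=(r^i_n)$ of \emph{labels} $r^i_n\in[R_i]$, indexed by $1\leq i\leq d$ and $n\geq1$. It determines the point $z(r)$ with coordinates
\[
z(r)_i=\sum_{n=1}^\infty e_i(r_n^1,\dots,r_n^i)\,M_i^{-n}.
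\]
We call the set $F$ of all such points a \emph{uniform sponge}, and write
\[
s_i=\frac{\log R_i}{\log M_i},\qquad s(F)=s_1+\dots+s_d .
\]
When $d=2$, this is a Bedford--McMullen carpet with $R_1$ columns, each containing $R_2$ rectangles. We use only the lower half of the digits so that differences of points have well behaved expansions.

\section{Results}

We begin by specifying the projections to which our results apply. Let $1\leq k<d$. A linear map $\pi:\R^d\to\R^k$ is \emph{admissible} if one of the following holds.
\begin{itemize}
\item[(A1)] The numbers $1/\log m_1,\dots,1/\log m_d$ are linearly independent over $\Q$, and every $k\times k$ minor of $\pi$ is non-zero.
\item[(A2)] $k=1$, $\log m_i/\log m_j\notin\Q$ whenever $i\neq j$, and every coefficient of $\pi$ is non-zero.
\item[(A3)] $d=2$, $k=1$, and the two coefficients of $\pi$ are linearly independent over $\Q$.
\end{itemize}
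For $d=2$, conditions (A1) and (A2) coincide. In higher dimensions (A2) covers bases such as $(2,3,5)$. The independence in (A1) holds, for example, for pairwise multiplicatively independent bases of the form $2^a3^b$, because $\log3/\log2$ is transcendental.

\begin{thm}\label{main}
Let $\mu$ be an invariant measure and let $Z$ be a Borel set with $\mu(Z)>0$. Let $g$ be a $C^1$ map from an open neighbourhood of $Z$ to $\R^k$ such that $Dg(z)$ is admissible for every $z\in Z$. Then
\[
\hd g(Z)\geq\min\{k,\dim\mu\}.
\]
\end{thm}

We prove Theorem \ref{main} in Section \ref{proofs}. No ergodicity, mixing or specification is assumed. For linear maps we obtain the following.

\begin{cor}\label{linear}
Let $\pi:\R^d\to\R^k$ be admissible. Then
\[
\hd\pi(X)=\min\{k,\hd X\}\qquad\text{and}\qquad\dim\pi\mu=\min\{k,\dim\mu\}
\]
for every invariant set $X$ and every invariant measure $\mu$. If $\mu$ is ergodic, then $\pi\mu$ is exact dimensional.
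\end{cor}

The next statement is the planar case, and it settles both of the problems described in the introduction.

\begin{cor}\label{planar}
Let $2\leq m<n$ and let $\pi(x,y)=x+\lambda y$ with $\lambda\neq0$. If at least one of $\log m/\log n$ and $\lambda$ is irrational, then (\ref{expected}) holds for every invariant set and every invariant measure.
\end{cor}

In Section \ref{counter} we show that each remaining direction is exceptional for some ergodic measure. The non-linear statement gives the dimension of all pinned distance sets, with no arithmetic hypothesis.

\begin{cor}\label{distance}
Let $2\leq m<n$ and let $X\subseteq[0,1)^2$ be an invariant set. Then, for every $p\in\R^2$,
\[
\hd\{|z-p|:z\in X\}=\min\{1,\hd X\}.
\]
\end{cor}

Theorem \ref{main} comes from two independent results. The first is the approximation from outside. Here $F+C=\{x+c:x\in F,\ c\in C\}$.

\begin{prop}\label{outside}
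Let $\mu$ be an ergodic invariant measure and let $\eps\in(0,1)$. There are a uniform sponge $F$ and a compact set $C$ such that
\[
s(F)\leq\dim\mu+\eps,\qquad\ubd C\leq\eps,\qquad\mu(F+C)\geq1-\eps.
\]
The pair $(F,C)$ can be taken from a countable family which does not depend on $\mu$ or $\eps$.
\end{prop}

The second says that \emph{every} subset of $F+C$ of nearly full dimension has a large image.

\begin{thm}\label{stable}
Let $F$ be a uniform sponge, put $s=s(F)$, let $C\subset\R^d$ be bounded, and let $Z\subseteq F+C$ be non-empty. Let $g$ be a $C^1$ map from an open neighbourhood of $Z$ to $\R^k$ such that $Dg(z)$ is admissible for every $z\in Z$. Then
\[
\hd g(Z)\ \geq\ \min\{k,s\}-(d+1)\big(s+\ubd C-\hd Z\big).
\]
\end{thm}

It is essential that the factor $d+1$ does not depend on $F$, because the sponge in Proposition \ref{outside} changes with $\eps$. Under (A1) the proof of Theorem \ref{stable} is elementary. In particular, (\ref{expected}) for independent $m$ and $n$ relies on no earlier projection theorem. Under (A2) and (A3) we use Shmerkin's theorem on $L^q$ dimensions \cite{shmerkin}.

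Several of our ingredients have precedents. Kenyon and Peres \cite{kp} enclosed invariant sets in self-affine sponges to prove Theorem \ref{kpthm}. Jordan and Rapaport \cite{jr} passed from Bernoulli to ergodic measures on self-similar sets by means of $L^q$ estimates. Adding up entropy over scales is the method of \cite{hs}. Forms of Marstrand's theorem which survive passage to large subsets are used in \cite{fjs,gmr}, and Austin's proof \cite{austin} of the Shmerkin--Wu theorem \cite{shmerkin,wu} is close in spirit. In the plane, Theorem \ref{stable} is related to Algom's slicing theorem for carpets \cite{algom}, whose methods may well give a better constant for independent bases.

Our results have two limitations. For $k\geq2$ we need the linear independence in (A1), and we do not know whether pairwise independence is enough. Also, the results are specific to Hausdorff dimension. The analogue of (\ref{expected}) for box dimension already fails for some Bedford--McMullen carpets \cite{bff}.

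\section{Examples}

\subsection{An invariant set which contains no carpet}

Let $m=2$, $n=3$ and $\alpha=\log2/\log(3/2)$, which is irrational. Let $D=\{(0,1),(0,2),(1,1)\}$. Consider the sequences $\omega$ for which there is $\phi\in\R$ such that $\omega_j\in D$ when the fractional part of $\phi+j\alpha$ is less than $1/2$, and $\omega_j=(0,0)$ otherwise. Let $X$ be the invariant set coded by the closure of this family. It has no periodic points, so it contains no invariant carpet or sofic set, and approximation from within is not available.

The pattern of places occupied by $D$ has zero entropy and density $1/2$. So the entropies $h_1$ and $h_2$ of an ergodic measure on $X$ are at most half those of some Bernoulli measure on $D^{\mathbb{N}}$, with equality when the letters from $D$ are chosen independently. By Theorem \ref{kpthm}, $\hd X$ is half the dimension of the carpet with digit set $D$. Corollary \ref{planar} now gives
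\[
\hd\{x+\lambda y:(x,y)\in X\}=\hd X=\tfrac12\log_2\big(1+2^{\log2/\log3}\big)=0.6748\ldots
\]
for every $\lambda\neq0$.

This example also shows the difficulty which the proof has to overcome. Magnify a rectangle of width $2^{-a}$ and height $3^{-b}$, where $\varrho=2^a3^{-b}$ is comparable to $1$. The slope $\lambda$ becomes $\lambda\varrho$. The horizontal and vertical digits now in view are governed by the orbits of $\phi+a\alpha$ and $\phi+b\alpha$, and
\[
(a-b)\alpha\equiv\frac{\log\varrho}{\log(3/2)}\pmod 1 .
\]
Thus the rules governing the magnified picture determine the new slope up to finitely many possibilities. One cannot fix the picture and average over the slope, as is done for Bernoulli measures.

\subsection{Counterexamples in the remaining directions}\label{counter}

The condition on minors is necessary. If the minor of $\pi$ belonging to a set of $k$ coordinates vanishes, then Lebesgue measure on the corresponding coordinate subtorus is ergodic and $k$-dimensional, while its image has dimension less than $k$. In the plane, this accounts for the two principal directions.

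Now suppose that $m$ and $n$ are powers of an integer $c$, and that $\lambda=a/b\neq0$ is rational. Put $l=|a|+|b|+1$ and choose $B=c^P>l^2$. Let $\nu$ be the law of a number whose base $B$ digits are independent and uniform on $\{0,\dots,l-1\}$. Then $\nu\times\nu$ is invariant and ergodic for $T^P$. Hence $\mu=P^{-1}\sum_{j<P}T^j(\nu\times\nu)$ is ergodic for $T$, and $\dim\mu=2\log l/\log B<1$. For $(x,y)$ in the support of $\nu\times\nu$, the number $bx+ay$ lies in a self-similar set with ratio $1/B$ and at most $(l-1)^2+1<l^2$ maps. Therefore $\dim\pi\mu<\dim\mu$ for $\pi(x,y)=x+\lambda y$, and Corollary \ref{planar} is sharp.

\section{Proofs}\label{proofs}

\subsection{Preliminary results}\label{prelim}

We first remove the surjectivity assumption from Theorem \ref{kpthm}.

\begin{lma}\label{full}
Every invariant set $X$ with $\hd X>0$ carries an ergodic invariant measure of dimension $\hd X$.
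\end{lma}

\begin{proof}
Let $\widetilde X\subseteq[0,1]^d$ be the compact set lying over $X$, and let $S(z)=(z_i/m_i)_i$. The inhomogeneous attractor of $S$ with condensation set $\widetilde X$ is $\{0\}\cup\bigcup_{j\geq0}S^j(\widetilde X)$. Its image $X'$ in the torus is closed, and satisfies $T(X')=X'$ and $\hd X'=\hd X$. Apply Theorem \ref{kpthm} to $X'$. Every orbit in $X'$ enters $X\cup\{0\}$ and stays there, so the resulting measure is carried by $X\cup\{0\}$. It has positive dimension, so it gives no mass to $0$.
\end{proof}

Let $F$ be a uniform sponge and put $s=s(F)$. For $t\geq0$ write
\[
b_i=\log M_i,\qquad a_i(t)=\lfloor t/b_i\rfloor,\qquad\theta_i(t)=t/b_i-a_i(t).
\]
For $\theta\in[0,1]^d$, let $\Lambda_\theta$ be the diagonal matrix with entries $M_i^{\theta_i}$. Note that $M_i^{-a_i(t)}=e^{-t}M_i^{\theta_i(t)}$.

We call a pair $(i,n)$ a \emph{site}, and say that its \emph{depth} is $nb_i$. For an array $r$, let $Q_t(r)$ be the family of its labels at sites of depth at most $t$. Since $b_1<\dots<b_d$, these labels determine the first $a_i(t)$ digits of $z(r)_i$ for every $i$. Thus
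\begin{equation}\label{cube}
Q_t(r)=Q_t(r')\quad\Longrightarrow\quad|z(r)-z(r')|\leq\sqrt d\,M_d\,e^{-t}.
\end{equation}
The number of possible values of $Q_t$ is $\prod_iR_i^{a_i(t)}\leq e^{st}$. In particular, $\ubd F\leq s$.

Next we introduce a random vector which describes the difference of two nearby points of $F$. Let $p_i$ be the law of
\[
e_i(r^1,\dots,r^{i-1},r^i)-e_i(r^1,\dots,r^{i-1},\widetilde r^{\,i}),
\]
where all the labels are independent and uniform. This is a measure on the integers of modulus at most $(M_i-1)/2$. By injectivity, each of its atoms has mass at most $1/R_i$. Let
\[
U=(U_1,\dots,U_d),\qquad U_i=\sum_{n=1}^\infty V^i_nM_i^{-n},
\]
where the $V^i_n$ are independent and $V^i_n$ has law $p_i$. If the first non-zero digit of $U_i$ is at place $n$, then $|U_i|\geq M_i^{-n}/2$, and this event has probability at most $R_i^{1-n}$. Hence $U_i\neq0$ almost surely, and
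\begin{equation}\label{moment}
\E\,|U_i|^{-\beta}<\infty\qquad\text{for }0<\beta<s_i .
\end{equation}
Given a linear map $\pi:\R^d\to\R^k$, we write $\nu_\theta$ for the law of $\pi\Lambda_\theta U$.

The following two results are needed only under (A2) and (A3). The first is \cite[Theorem 1.11]{shmerkin}.

\begin{thm}[Shmerkin]\label{lq}
Let $S$ be a uniquely ergodic continuous map of a compact metric space $G$, with invariant measure $P$, and let $\varrho\in(0,1)$. For $\theta\in G$, let $\Gamma(\theta)$ be a finitely supported probability measure on $\R$, where the number and the positions of the atoms are uniformly bounded. Let $\mu_\theta$ be the law of $\sum_{j\geq0}\varrho^jW_j$, where the $W_j$ are independent with laws $\Gamma(S^j\theta)$. Assume the following.
\begin{itemize}
\item[(i)] No $\mu_\theta$ has an atom.
\item[(ii)] Outside a closed $P$-null set, $\mu_\theta$ is weakly continuous in $\theta$, and $\Gamma(\theta)$ has a locally constant number of atoms, whose positions and masses are continuous in $\theta$.
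\item[(iii)] For $P$-almost all $\theta$ there is $c>0$ such that, for infinitely many $n$, distinct choices of atoms $y_j$ of $\Gamma(S^j\theta)$, $0\leq j<n$, give sums $\sum_{j<n}\varrho^jy_j$ which are at least $e^{-cn}$ apart.
\end{itemize}
Then, for every $q>1$ and uniformly in $\theta\in G$,
\[
\lim_{l\to\infty}\frac{\log\sum_I\mu_\theta(I)^q}{-(q-1)\,l\log2}
=\min\Bigg\{1,\ \frac{\int\log\sum_y\Gamma(\vartheta)(\{y\})^q\,dP(\vartheta)}{(q-1)\log\varrho}\Bigg\},
\]
where $I$ ranges over the dyadic intervals of length $2^{-l}$.
\end{thm}

The second is a consequence of the Tur\'an--Nazarov inequality \cite{nazarov} and the linear independence of distinct exponentials. If $w_1,\dots,w_d$ are distinct real numbers, then there is $K$ such that, for all non-zero $(c_1,\dots,c_d)\in\R^d$ and all $\delta>0$,
\begin{equation}\label{turan}
\mathrm{Leb}\Big\{u\in[0,1]:\Big|\sum_ic_ie^{w_iu}\Big|\leq\delta\Big\}\leq K\Big(\frac{\delta}{\max_i|c_i|}\Big)^{1/(d-1)}.
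\end{equation}

\subsection{Proof of Proposition \ref{outside}}

For rational $\rho\in(0,1/2)$ and $j_0\geq1$, let $C(\rho,j_0)$ be the compact set of points $\Pi\omega$ such that, for every $j\geq j_0$, at most $\rho j$ of the letters $\omega_1,\dots,\omega_j$ are non-zero. The first $j$ letters locate a point to within $\sqrt d\,m_1^{-j}$. Counting them gives
\[
\ubd C(\rho,j_0)\leq\frac{-\rho\log\rho-(1-\rho)\log(1-\rho)+\rho\log|\mathcal{A}|}{\log m_1}.
\]
Fix $\rho$ so small that the right hand side is at most $\eps$. There are only countably many sets $C(\rho,j_0)$ and countably many uniform sponges, so the last assertion of the proposition will be automatic.

Let $\eta=\min\{\eps\rho/8,\ \eps/(6d)\}$. We identify a word $u\in\mathcal{A}^N$ with a vector $(u^1,\dots,u^d)$ of integers $0\leq u^i<m_i^N$, by reading its $i$th row in base $m_i$. Let $\mathbb{P}_i(u)$ be the probability that the first $i$ rows of $\omega_1\dots\omega_N$ agree with those of $u$, so that $\mathbb{P}_0(u)=1$. Call $u$ \emph{typical} if
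\[
e^{-N(h_i+\eta)}\leq\mathbb{P}_i(u)\leq e^{-N(h_i-\eta)}\qquad\text{for }1\leq i\leq d.
\]
By the Shannon--McMillan theorem, we can choose $N\geq\max\{4/\rho,\ 2d/\eps\}$ so that the atypical words have total probability at most $\eta$.

Comparing $\mathbb{P}_i$ with $\mathbb{P}_{i-1}$ shows that, once $u^1,\dots,u^{i-1}$ are fixed, at most $e^{N(h_i-h_{i-1}+2\eta)}$ values of $u^i$ occur in typical words. Put
\[
R_i=\min\big\{m_i^N,\ \lfloor e^{N(h_i-h_{i-1}+2\eta)}\rfloor+1\big\}\geq2 .
\]
For every $(u^1,\dots,u^{i-1})$, choose a set of exactly $R_i$ integers in $[0,m_i^N)$ which contains $0$ and all of these values. Enumerating the chosen sets, one coordinate at a time, defines functions $e_1,\dots,e_d$ as in Section \ref{sponges}, for the bases $M_i=m_i^{N+1}$. Let $F$ be the resulting uniform sponge. Its digit set contains the zero vector and every typical word. Moreover
\[
s_i\leq\frac{h_i-h_{i-1}}{\log m_i}+3\eta+\frac1N,
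\]
so that $s(F)\leq\dim\mu+\eps$ by (\ref{ly}).

Now cut $\omega$ into consecutive blocks of length $N+1$. Call a block \emph{bad} if its last $N$ letters form an atypical word. Apply Birkhoff's theorem to the $(N+1)$th power of the shift, which need not be ergodic. It shows that the bad blocks have a frequency almost surely, and that the mean of this frequency is at most $\eta$. By Markov's inequality, the frequency is at most $\rho/4$ with probability at least $1-\eps/2$.

Let $\omega'$ be obtained from $\omega$ by replacing with zero the first letter of every block and all the letters of every bad block. Let $\omega''=\omega-\omega'$. Then
\[
\Pi\omega=\Pi\omega'+\Pi\omega''\qquad\text{and}\qquad\Pi\omega'\in F .
\]
With probability at least $1-\eps/2$, the non-zero letters of $\omega''$ have upper density at most $1/(N+1)+\rho/4<\rho$. So, for large enough $j_0$, we have $\Pi\omega''\in C(\rho,j_0)$ with probability at least $1-\eps$. Taking $C=C(\rho,j_0)$ completes the proof. \hfill\qed

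\subsection{An estimate for differences}

In this section and the next, $F$ is a uniform sponge, $s=s(F)$ and $\sigma=\min\{k,s\}$. The following lemma is the only place where admissibility is used.

\begin{lma}\label{collide}
Let $\pi$ be admissible and let $K,\eps>0$. There are arbitrarily large $\tau$ such that
\[
\limsup_{J\to\infty}\frac1J\sum_{j=1}^J\nu_{\theta(j\tau)}\big(B(0,Ke^{-\tau})\big)\leq e^{-(\sigma-\eps)\tau}.
\]
\end{lma}

\begin{proof}[Proof under (A1)]
This is a variant of Kaufman's energy argument \cite{kaufman}. Choose $\beta_i\in(0,s_i)$, slightly smaller than $s_i\sigma/s$, so that $\sigma-\eps/2\leq\sum_i\beta_i\leq k$. Let $\delta\in(0,1]$, let $x\in\R^d$ have non-zero coordinates, and put $y_i=\min\{1,\delta/|x_i|\}$. Let $I\subset\{1,\dots,d\}$ index the $k$ smallest of the $y_i$.

Fix $\theta_i$ for $i\notin I$. The columns of $\pi$ indexed by $I$ form an invertible matrix. So the condition $|\pi\Lambda_\theta x|\leq\delta$ confines each $M_i^{\theta_i}x_i$ with $i\in I$ to an interval of length $O(\delta)$, and hence confines $\theta_i\in[0,1]$ to a set of measure $O(y_i)$. Since $0<\beta_i\leq1$ and $\sum_i\beta_i\leq k$, the choice of $I$ gives $\prod_{i\in I}y_i\leq\prod_{i=1}^dy_i^{\beta_i}$. Therefore
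\[
\mathrm{Leb}\{\theta\in[0,1]^d:|\pi\Lambda_\theta x|\leq\delta\}\leq O(1)\prod_{i=1}^d\big(\delta/|x_i|\big)^{\beta_i}.
\]
Put $x=U$ and take expectations. By independence and (\ref{moment}),
\begin{equation}\label{average}
\int_{[0,1]^d}\nu_\theta(B(0,\delta))\,d\theta=O\big(\delta^{\sigma-\eps/2}\big).
\end{equation}

By (A1), the numbers $1,\tau/b_1,\dots,\tau/b_d$ are linearly independent over $\Q$ for all but countably many $\tau$. For such $\tau$, the sequence $\theta(j\tau)$ is equidistributed in $[0,1]^d$. The integrand in (\ref{average}) is upper semicontinuous. So the upper limit in the lemma is at most the integral (\ref{average}) with $\delta=Ke^{-\tau}$, and this is at most $e^{-(\sigma-\eps)\tau}$ when $\tau$ is large.
\end{proof}

\begin{proof}[Proof under (A2) or (A3)]
Write $\pi(z)=\sum_i\lambda_iz_i$. Let $S$ be the translation of the torus by $(b_1/b_i)_i$, and let $G$ be the closed subgroup generated by this vector, viewed as a subset of $[0,1)^d$. Then $S$ is uniquely ergodic on $G$, with Haar measure $P$, and $\theta(t)\in G$ whenever $t$ is a multiple of $b_1$.

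Call $i$ \emph{active} at $\theta$ if $\theta_i+b_1/b_i\geq1$. Then $(S\theta)_i$ equals $\theta_i+b_1/b_i-1$ when $i$ is active, and $\theta_i+b_1/b_i$ otherwise. Integrating, we see that $i$ is active with probability $b_1/b_i$. Let $\varrho=1/M_1$, and let $\Gamma(\theta)$ be the law of
\[
\sum_{i\text{ active at }\theta}\lambda_iM_i^{\theta_i-1}V^i_1 .
\]
The number $\varrho M_i^{(S\theta)_i}$ equals $M_i^{\theta_i-1}$ when $i$ is active, and $M_i^{\theta_i}$ otherwise. By induction, $\sum_{j<n}\varrho^jW_j$ can therefore be realised as
\begin{equation}\label{partial}
\sum_{i=1}^d\lambda_iM_i^{\theta_i}\sum_{l=1}^{n_i}V^i_lM_i^{-l},\qquad n_i=\lfloor\theta_i+nb_1/b_i\rfloor\leq n.
\end{equation}
In particular, the measure $\mu_\theta$ of Theorem \ref{lq} is $\nu_\theta$. Condition (i) holds because $U_1$ is the difference of two independent non-atomic random variables.

We turn to (iii). The atoms of $p_i$ are distinct modulo $M_i$. So different choices of the digits $V^i_l$ give different values of the inner sum in (\ref{partial}), and these values lie in $M_i^{-n}\Z\cap[-1/2,1/2]$. It is enough to show that, for almost all $\theta$, there is $c$ such that the following holds for infinitely many $n$:
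\begin{equation}\label{sep}
\Big|\sum_i\lambda_iM_i^{\theta_i}x_i\Big|\geq e^{-cn}\quad\text{for all non-zero }x\in\prod_i\big(M_i^{-n}\Z\cap[-1,1]\big).
\end{equation}

Assume (A2), and let $\mathfrak g\subseteq\R^d$ be the Lie algebra of $G$. For $i\neq j$, the numbers $b_1/b_i$ and $b_1/b_j$ are not both rational, so the projection of $G$ to these two coordinates is infinite. The corresponding projection of $\mathfrak g$ is then a non-zero rational subspace of $\R^2$, and cannot lie in the irrational line $b_iv_i=b_jv_j$. Hence there is $v\in\mathfrak g\cap[-1,1]^d$ for which the numbers $b_iv_i$ are distinct.

Fix $\theta\in G$, and suppose that (\ref{sep}) fails at the point $\theta+uv\pmod 1$, where $u\in[0,1]$. Then
\[
\Big|\sum_i\lambda_iM_i^{\theta_i-l_i}x_i\,e^{b_iv_iu}\Big|<e^{-cn}
\]
for some $x$ as in (\ref{sep}) and some $l\in\{-1,0,1\}^d$. There are $O(M_d^{dn})$ pairs $(x,l)$. For each of them, some coefficient in this sum has modulus at least $M_d^{-n-1}\min_i|\lambda_i|$. So, if $c$ is large enough, (\ref{turan}) shows that such $u$ form a set of measure $O(2^{-n})$, uniformly in $\theta$. Since $P$ is invariant under translation by $uv$, Fubini's theorem shows that (\ref{sep}) fails on a set of $P$-measure $O(2^{-n})$. Now apply the Borel--Cantelli lemma.

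Assume instead (A3). We may suppose that $b_1/b_2$ is rational, since otherwise (A2) holds. Every $\theta\in G$ has $\theta_1=0$ and $M_2^{\theta_2}=M_1^jM_2^{-\lfloor jb_1/b_2\rfloor}$ for some integer $j$. So $\alpha=\lambda_2M_2^{\theta_2}/\lambda_1$ is irrational. We use the argument of Shmerkin and Solomyak reported in \cite{hochman}. Put $B=M_1M_2$ and $c=5\log B$, and suppose that (\ref{sep}) fails for all large $n$. Then there are integer vectors $(f_n,g_n)\neq0$, with entries of modulus at most $B^n$, such that
\[
|f_n+\alpha g_n|<B^{-4n}/|\lambda_1| .
\]
For large $n$ this forces $g_n\neq0$ and $|f_ng_{n+1}-f_{n+1}g_n|<1$. So $f_n/g_n$ is eventually constant. It also tends to $-\alpha$, which is a contradiction. This proves (iii) in both cases.

Next we check (ii). If $b_1/b_i$ is rational, then $\theta_i$ is locally constant on $G$. If it is irrational, then the set where $\theta_i\in\{0,1-b_1/b_i\}$ is closed and null. Off these sets, the coordinates $\theta_i$ are continuous and the set of active indices is locally constant. In the remaining open set, the points at which two choices of digits give the same atom of $\Gamma(\theta)$ form a relatively closed set, which is null by (\ref{sep}). This gives (ii). It also shows that, for almost all $\theta$,
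\[
\sum_y\Gamma(\theta)(\{y\})^q=\prod_{i\text{ active}}\ \sum_yp_i(\{y\})^q\leq\prod_{i\text{ active}}R_i^{1-q}.
\]
Hence the limit in Theorem \ref{lq} is at least $\min\{1,\ b_1^{-1}\sum_i(b_1/b_i)\log R_i\}=\sigma$.

Choose $q$ so that $\sigma/q<\eps/2$. For large $l$, every $\theta\in G$ and every dyadic interval $I$ of length $2^{-l}$ then satisfy
\[
\nu_\theta(I)\leq\Big(\sum_{I'}\nu_\theta(I')^q\Big)^{1/q}\leq2^{-l(\sigma-\eps/2)}.
\]
So $\nu_\theta(B(0,Ke^{-\tau}))\leq e^{-(\sigma-\eps)\tau}$ for all $\theta\in G$ and all large $\tau$. Any large multiple of $b_1$ will serve as $\tau$.
\end{proof}

\subsection{Proof of Theorem \ref{stable}}

We first prove a version at a single scale. The idea is that a set which is nearly as large as $F$ cannot afford to select unusual digits at many scales, even when its selection is correlated with the slope.

\begin{prop}\label{discrete}
Let $\pi$ be admissible and let $\eps\in(0,1)$. There are $\kappa>0$ and $L_0$ with the following property. If $L\geq L_0$, $E\subseteq F$ is non-empty, and $g:E\to\R^k$ satisfies
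\begin{equation}\label{almost}
|g(z)-g(z')-\pi(z-z')|\leq\kappa|z-z'|\qquad(z,z'\in E),
\end{equation}
then
\[
\log N_{e^{-L}}(g(E))\ \geq\ (\sigma-\eps)L-(d+1)\big(sL-\log N_{e^{-L}}(E)\big).
\]
\end{prop}

\begin{proof}
Let $\tau\geq1$ be a parameter, to be fixed at the end, and put $\kappa=e^{-\tau}$. The constants $K_1,K_2,\dots$, and those implied by the $O$ notation, depend only on $F$ and $\pi$. We write $H$ for Shannon entropy.

\medskip
\noindent\emph{Step 1: the entropy deficit.} For each value taken by $Q_L$ on the arrays $r$ with $z(r)\in E$, select one such array. Let $r$ be chosen uniformly at random from those selected. By (\ref{cube}), $H(Q_L)\geq\log N_{e^{-L}}(E)-O(1)$.

List the sites of depth at most $L$ in order of increasing depth, breaking ties arbitrarily. For such a site $x=(i,n)$, put
\[
\Delta_x=\log R_i-H\big(r^i_n\ \big|\ \text{the labels at earlier sites}\big)\geq0 .
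\]
By the chain rule,
\begin{equation}\label{deficit}
\Delta:=\sum_x\Delta_x\leq sL-\log N_{e^{-L}}(E)+O(1).
\end{equation}
For a set $B$ of these sites, let $r_B$ be the family of labels on $B$, and let $n(B)$ be the number of possible labellings of $B$. Since conditioning does not increase entropy, the chain rule also gives
\begin{equation}\label{sub1}
\log n(B)-H(r_B)\leq\sum_{x\in B}\Delta_x .
\end{equation}
In the same way, if every site of $B$ has depth greater than $t$, then
\begin{equation}\label{sub2}
\log n(B)-H(r_B\mid Q_t)\leq\sum_{x\in B}\Delta_x .
\end{equation}

\medskip
\noindent\emph{Step 2: windows.} Fix an integer $j_0\geq1$ such that $(j_0+1)b_{i-1}\leq j_0b_i$ for $2\leq i\leq d$. Let $J=\lfloor L/\tau\rfloor$, and consider $t=j\tau$ with $j_0\leq j<J$. Put $\ell_i=\lfloor\tau/b_i\rfloor$ and
\begin{gather*}
I_i(t)=\{a_i(t)+1,\dots,a_i(t)+\ell_i\},\\
A_t=\bigcup_{i=1}^d\{(i',n):i'<i,\ n\in I_i(t)\},\qquad B_t=\bigcup_{i=1}^d\{(i,n):n\in I_i(t)\}.
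\end{gather*}
The sites of $B_t$ have depth in $(t,t+\tau]$. By the choice of $j_0$, the sites of $A_t$ have depth at most $t$. It follows that $Q_t$ determines $r_{A_t}$, and that the intervals $I_1(t),\dots,I_d(t)$ are disjoint. For fixed $i$, the intervals $I_i(j\tau)$ are also disjoint as $j$ varies. So, as $j$ varies, a given site belongs to at most one of the sets $B_{j\tau}$ and to at most $d$ of the sets $A_{j\tau}\cup B_{j\tau}$.

Given labellings $\xi$ of $A_t$ and $\eta$ of $B_t$, define $w(\xi,\eta)\in\R^d$ by
\[
w(\xi,\eta)_i=\sum_{n\in I_i(t)}e_i(r^1_n,\dots,r^i_n)\,M_i^{a_i(t)-n},
\]
where the labels are read from $\xi$ and $\eta$. Suppose that two arrays $r',r''$ have the same $Q_t$. They induce a common labelling $\xi$ of $A_t$, and labellings $\eta',\eta''$ of $B_t$. Since $M_i^{-a_i(t)-\ell_i}\leq M_i^2e^{-t-\tau}$, we have
\begin{equation}\label{zoom}
z(r')-z(r'')=e^{-t}\Lambda_{\theta(t)}\big(w(\xi,\eta')-w(\xi,\eta'')\big)+O(e^{-t-\tau}).
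\end{equation}

Let $Y_t$ be the cube of the grid of side $e^{-t}$ in $\R^k$ which contains $g(z(r))$. Suppose that two of the selected arrays have the same $Q_t$ and the same $Y_{t+\tau}$. By (\ref{cube}), (\ref{almost}) and the choice of $\kappa$, we have $|\pi(z(r')-z(r''))|=O(e^{-t-\tau})$. So (\ref{zoom}) gives
\begin{equation}\label{close}
\big|\pi\Lambda_{\theta(t)}\big(w(\xi,\eta')-w(\xi,\eta'')\big)\big|\leq K_1e^{-\tau}.
\end{equation}
For arbitrary labellings $\xi$ and $\eta'$, let $v(\xi,\eta')>0$ be the proportion of all labellings $\eta''$ of $B_t$ which satisfy (\ref{close}).

Let $\xi,\eta',\eta''$ be independent and uniform. Because the intervals $I_i(t)$ are disjoint, $w(\xi,\eta')-w(\xi,\eta'')$ has the same law as the vector obtained from $U$ by keeping the first $\ell_i$ digits of each $U_i$. That vector is within $O(e^{-\tau})$ of $U$. Hence the average of $v$ over all labellings of $A_t\cup B_t$ is at most
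\[
\Psi_j:=\nu_{\theta(j\tau)}\big(B(0,K_2e^{-\tau})\big).
\]

\medskip
\noindent\emph{Step 3: the entropy gained in one window.} From now on, $\xi=r_{A_t}$ and $\eta=r_{B_t}$ are the labellings induced by the random array $r$. Given $Q_t$ and $Y_{t+\tau}$, every possible value of $\eta$ is related to the actual one by (\ref{close}). So there are at most $n(B_t)\,v(\xi,\eta)$ possible values, and
\[
H(\eta\mid Q_t)\leq H(Y_{t+\tau}\mid Q_t)+H(\eta\mid Q_t,Y_{t+\tau})\leq H(Y_{t+\tau}\mid Q_t)+\log n(B_t)+\E\log v(\xi,\eta).
\]
By Jensen's inequality,
\[
\E\log v(\xi,\eta)+H(\xi,\eta)\leq\log\sum_{\xi',\eta'}v(\xi',\eta')\leq\log\Psi_j+\log n(A_t\cup B_t).
\]
Combining these two estimates with (\ref{sub1}) and (\ref{sub2}) yields
\begin{equation}\label{gain}
H(Y_{t+\tau}\mid Q_t)\ \geq\ -\log\Psi_j-\sum_{x\in B_t}\Delta_x-\sum_{x\in A_t\cup B_t}\Delta_x .
\end{equation}

\medskip
\noindent\emph{Step 4: summing over windows.} Clearly $H(Y_t\mid Y_{t+\tau})=O(1)$. Also $H(Y_t\mid Q_t)=O(1)$, by (\ref{cube}) and (\ref{almost}). Hence
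\begin{align*}
H(Y_{t+\tau})-H(Y_t)&=H(Y_{t+\tau}\mid Y_t)-H(Y_t\mid Y_{t+\tau})\\
&\geq H(Y_{t+\tau}\mid Q_t)-H(Y_t\mid Q_t)-H(Y_t\mid Y_{t+\tau})\\
&\geq H(Y_{t+\tau}\mid Q_t)-K_3 .
\end{align*}
Sum this over $j_0\leq j<J$, using (\ref{gain}), the multiplicity bounds from Step 2, and the convexity of $-\log$. We obtain
\[
H(Y_{J\tau})\ \geq\ (J-j_0)\Bigg(-\log\bigg(\frac1{J-j_0}\sum_{j=j_0}^{J-1}\Psi_j\bigg)-K_3\Bigg)-(d+1)\Delta .
\]
Now choose $\tau\geq\max\{1,\,4(K_3+\log2)/\eps\}$ as in Lemma \ref{collide}, applied with $K_2$ and $\eps/4$. The numbers $\Psi_j$ do not depend on $E$ or $g$, and for large $L$ their average is at most $2e^{-(\sigma-\eps/4)\tau}$. Therefore
\[
H(Y_{J\tau})\geq(J-j_0)\,\tau\,(\sigma-\eps/2)-(d+1)\Delta .
\]
Finally, $H(Y_{J\tau})\leq\log N_{e^{-L}}(g(E))+O(1)$ because $J\tau\leq L$. The proposition follows from (\ref{deficit}) once $L_0$ is large enough.
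\end{proof}

We can now prove Theorem \ref{stable}. Put $\zeta=\ubd C$ and fix $\eps\in(0,1)$. For each $z_0\in Z$, let $\kappa$ be given by Proposition \ref{discrete} for $\pi=Dg(z_0)$. Choose $\delta>0$ such that $g$ is defined on $B(z_0,2\delta)$ and satisfies $\|Dg-\pi\|\leq\kappa$ there. Countably many of the balls $B(z_0,\delta)$ cover $Z$. Fix one of them, and let $Z'=Z\cap B(z_0,\delta)$.

Let $\beta>\hd g(Z)$ and let $L_1$ be large. We can cover $g(Z)$ by balls with radii $e^{-L}$, for integers $L\geq L_1$, using at most $e^{\beta L}$ balls of radius $e^{-L}$ for each $L$. Let $Z_L$ be the set of points of $Z'$ which $g$ maps into one of the balls of radius $e^{-L}$. Thus $Z'=\bigcup_{L\geq L_1}Z_L$.

Choose an $e^{-L}$-dense subset $C_L$ of $C$ with at most $e^{(\zeta+\eps)L}$ elements. For $c\in C_L$, let
\[
E_c=\{x\in F:\operatorname{dist}(x+c,Z_L)\leq e^{-L}\}.
\]
Since $Z\subseteq F+C$, every point of $Z_L$ is within $e^{-L}$ of one of the sets $E_c+c$. These sets lie in $B(z_0,2\delta)$. So, by the mean value inequality, the map $x\mapsto g(x+c)$ satisfies (\ref{almost}) on $E_c$. The image of $E_c$ under this map has covering number $O(e^{\beta L})$ at scale $e^{-L}$. For non-empty $E_c$, Proposition \ref{discrete} therefore gives
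\[
\log N_{e^{-L}}(E_c)\leq\Big(s+\frac{\beta-\sigma+\eps}{d+1}\Big)L+O(1).
\]
Summing over $c$, we find that $N_{e^{-L}}(Z_L)=O(e^{\gamma L})$, where
\[
\gamma=s+\zeta+\eps+\frac{\beta-\sigma+\eps}{d+1}>0
\]
and the implied constant does not depend on $L$ or $L_1$. For $\gamma'>\gamma$, the $\gamma'$-dimensional Hausdorff content of $Z'$ is thus at most a constant times $\sum_{L\geq L_1}e^{(\gamma-\gamma')L}$, which tends to $0$ as $L_1\to\infty$. So $\hd Z'\leq\gamma$, and by countable stability $\hd Z\leq\gamma$. Letting $\eps\to0$ and $\beta\to\hd g(Z)$, and rearranging, proves the theorem. \hfill\qed

\subsection{Proof of Theorem \ref{main} and its corollaries}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose first that $\mu$ is ergodic. Let $0<\eps<\mu(Z)$, and take $F$ and $C$ from Proposition \ref{outside}. The set $Z'=Z\cap(F+C)$ has positive measure, so
\[
\dim\mu\leq\hd Z'\leq\ubd(F+C)\leq s(F)+\eps\leq\dim\mu+2\eps .
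\]
Theorem \ref{stable}, applied to $Z'$, gives
\[
\hd g(Z)\geq\min\{k,\dim\mu-\eps\}-2(d+1)\eps .
\]
Letting $\eps\to0$ settles the ergodic case.

In general, consider those sets $F+C$ from the countable family in Proposition \ref{outside} whose Hausdorff dimension is less than $\dim\mu$. Each is $\mu$-null, so almost every ergodic component $\mu'$ of $\mu$ vanishes on all of them. Proposition \ref{outside} shows that $\mu'$ charges a set of the family of dimension at most $\dim\mu'+2\eps$, for every $\eps\in(0,1)$. Hence $\dim\mu'\geq\dim\mu$ for almost every component. Some such component has $\mu'(Z)>0$, and we apply the ergodic case to it.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{linear} and \ref{planar}]
If $\pi\mu(A)>0$, then Theorem \ref{main} with $Z=\pi^{-1}(A)\cap[0,1)^d$ gives $\hd A\geq\min\{k,\dim\mu\}$. Conversely, any set of positive $\mu$-measure contains a compact set of positive measure, and $\pi$ does not increase its dimension. Hence $\dim\pi\mu=\min\{k,\dim\mu\}$.

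In particular, the lower local dimension of $\pi\mu$ is at least this value almost everywhere, see \cite[Chapter 10]{techniques}. The upper local dimension of any measure on $\R^k$ is at most $k$ almost everywhere. If $\mu$ is ergodic, then the upper local dimension of $\pi\mu$ is also at most $\dim\mu$ almost everywhere, because $\mu$ is exact dimensional and $\pi$ is Lipschitz. So $\pi\mu$ is exact dimensional.

For sets, the upper bound is trivial, and the lower bound follows by applying Theorem \ref{main} to $Z=X$ and the measure from Lemma \ref{full}. Finally, the map in Corollary \ref{planar} satisfies (A1) when $\log m/\log n$ is irrational, and (A3) when $\lambda$ is irrational.
\end{proof}

\begin{proof}[Proof of Corollary \ref{distance}]
The map $g(z)=|z-p|$ is Lipschitz, which gives the upper bound. For the lower bound we may assume that $\hd X>0$, and take $\mu$ from Lemma \ref{full}. If $\mu$ charges a line through $p$, then it charges a half-line starting at $p$. On this half-line $g$ is an isometry, so $\hd g(X)\geq\dim\mu=\hd X$.

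Otherwise, let $Z$ be obtained from $X$ by removing the countably many lines through $p$ with rational or infinite slope. Then $\mu(Z)=1$, and $Dg(z)$ satisfies (A3) at every $z\in Z$. Theorem \ref{main} completes the proof.
\end{proof}

\end{document}
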